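\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\End}{\op{End}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\Ind}{\op{Ind}}
\newcommand{\Mat}{\op{Mat}}
\newcommand{\rad}{\op{rad}}
\newcommand{\tr}{\op{tr}}
\newcommand{\im}{\op{im}}
\newcommand{\T}{\mathsf T}
\newcommand{\Fbar}{\overline F}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em,itemsep=2.9pt}

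\title{Effective Kac theory for quivers and species}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a deterministic algorithm which constructs an absolutely
indecomposable representation for every positive root of a quiver, over
every prime field. The number of field operations is bounded by a
polynomial in the size of the quiver and the height of the root,
independently of the field. In particular, the construction problem over
a finite field is solvable in polynomial time. By contrast, completing a
partially given representation to an absolutely indecomposable one is
NP-complete.

The main step replaces Kac's counting argument by a bijection. Over a
finite field, an algebraically closed field, or a Laurent-series field
with algebraically closed residue field of characteristic zero, we match
the orbits of the unit group of an algebra on a bimodule with its orbits
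on the dual. This realizes every change of orientation and every simple
reflection on the indecomposable representations of a species, and
preserves residue endomorphism fields.
\end{abstract}
\maketitle

\begingroup\small
\tableofcontents
\endgroup

\section*{Introduction}

Kac's theorem tells us in which dimensions a quiver has an indecomposable
representation. Its proof does not produce one. We give a construction
that applies to every positive root and every field, and we show that it
takes polynomially many operations.

The reflection functors of Bernstein--Gelfand--Ponomarev \cite{BGP}
realize a simple reflection only at a sink or a source. To reach the
other vertices, Kac proved that the number of indecomposables over a
finite field is independent of the orientation
\cite{Kac80,Kac82,Kac83}; see also \cite{KR}. A finite group has equally
many orbits on a vector space and on its dual, but this gives no map
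between the two sets of orbits. The theorems of Deng--Xiao \cite{DX} and
Hubery \cite{Hubery} for species over finite fields also rest on counting.
Fei \cite{Fei} recently determined the number of indecomposables of each
rank and residue degree for species over $k((t))$. There the orientation
is changed for whole families, by a dimension estimate that again uses
point counts.

Explicit constructions are known for special roots. Ringel \cite{Rin98}
and Weist \cite{Weist} construct tree modules for real and imaginary
Schur roots. Ringel's universal extension functors \cite{Rin80} reach
further roots, but Wiedemann \cite{Wie} showed that they miss some real
roots. Kinser--Weist \cite{KW} obtain normal forms for various other
families. Crawley--Boevey \cite{CB} changes orientation by lifting to a
deformed preprojective algebra with a generic parameter. This treats all
primitive roots in characteristic zero. A generic parameter does not
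exist for a nonprimitive root, and it need not exist over a small finite
field.

Kac \cite{Kac19} proved that absolute indecomposability over a finite
field can be \emph{tested} in polynomial time. He also discussed the
problem of \emph{finding} an absolutely indecomposable representation of
a given root dimension, in connection with P versus NP. Random choice
does not solve it: away from Schur roots, the indecomposables lie in a
proper closed subset of the representation space.

\subsection*{Species and their representations}
Let $F$ be a perfect field. We say that $F$ has \emph{dimension at most
one} if every finite-dimensional division algebra over $F$ is
commutative. Finite fields and algebraically closed fields have this
property. So does $k((t))$ for $k$ algebraically closed of characteristic
zero \cite[Lemma~2.1]{Fei}.

A \emph{species} $\Lambda$ consists of finite extensions $F_i/F$, indexed
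by a finite set $I$, and finite-dimensional $F_i$-$F_j$-bimodules
$A_{ij}$ on which $F$ acts centrally. We assume $A_{ii}=0$ and allow
oriented cycles. A representation has finite-dimensional $F_i$-spaces
$M_i$ and $F_j$-linear maps $M_i\otimes_{F_i}A_{ij}\to M_j$. Its
\emph{rank} is $(\dim_{F_i}M_i)_i$. A quiver is the case $F_i=F$. Put
\[
 (\beta,\gamma)=2\sum_i[F_i:F]\beta_i\gamma_i
 -\sum_{i,j}(\dim_FA_{ij})(\beta_i\gamma_j+\beta_j\gamma_i),
 \qquad
 s_i\beta=\beta-\frac{(\beta,\epsilon_i)}{[F_i:F]}\epsilon_i,
\]
where $\epsilon_i$ is the standard basis. The \emph{fundamental region}
consists of the nonzero $\gamma\in\mathbb N^I$ with connected support and
$(\gamma,\epsilon_i)\le0$ for all $i$. The \emph{roots} are the Weyl
translates of the $\epsilon_i$ and, up to sign, of the fundamental region.

An indecomposable $M$ has \emph{residue endomorphism field} $L$ if
$\End(M)/\rad\End(M)\cong L$. It is absolutely indecomposable exactly
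when $L=F$. Write $\Ind_{\beta,L}(\Lambda)$ for the set of isomorphism
classes with rank $\beta$ and residue endomorphism field $L$.

\subsection*{Constructing indecomposables}
We count an arithmetic operation or a zero test in $F$ as one step. The
\emph{height} of $\alpha$ is $|\alpha|=\sum_i\alpha_i$.

\begin{theoremA}[Polynomial construction]
There is a deterministic algorithm which, given a prime field $F$, a
quiver $Q$ without loops, and a positive root $\alpha$, returns an
absolutely indecomposable representation of $Q$ over $F$ of dimension
$\alpha$. The number of steps is bounded by a polynomial in
$|Q_0|+|Q_1|+|\alpha|$ that does not depend on $F$.

For a species over a finite field of characteristic $p$, an
indecomposable of any prescribed positive root rank $\beta$ can be
constructed deterministically in time polynomial in the size of the
species, $|\beta|$, and $p$.
\end{theoremA}

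Scalar extension carries the first assertion to every field. Over
$\mathbb F_p$ the running time is polynomial in the size of $Q$, in
$|\alpha|$, and in $\log p$. Over $\mathbb Q$ we bound the number of
operations, but not the sizes of the rational numbers that occur. We do
not claim that the output is a tree module, so we do not settle Ringel's
question whether every root supports one.

One might try to choose the matrix entries one at a time, asking at each
stage whether an absolutely indecomposable completion still exists.
Proposition~\ref{prop:np} shows that this question is NP-complete over
every finite field, even in the fundamental region.

\subsection*{Reflection at an arbitrary vertex}
To \emph{reverse} a direct summand $A'$ of $A_{ij}$ is to remove it and
add its $F$-dual to $A_{ji}$. A \emph{reorientation} of $\Lambda$ is
obtained by finitely many reversals.

\begin{theoremB}[Reflection bijections]
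Let $\Lambda$ be a species over a field of dimension at most one. The
construction of Section~\ref{sec:duality} gives bijections
\[
 \Ind_{\beta,L}(\Lambda)\longrightarrow\Ind_{\beta,L}(\Lambda'),
 \qquad
 \Ind_{\beta,L}(\Lambda)\longrightarrow\Ind_{s_i\beta,L}(\Lambda)
 \quad(\beta\ne\epsilon_i)
\]
for every reorientation $\Lambda'$, every vertex $i$, and every $L$. Over
a fixed finite field, these bijections and their inverses can be computed
by a Las Vegas algorithm in polynomial time.
\end{theoremB}

Thus the classification of \emph{all} indecomposables at an imaginary
root is reduced to the fundamental region by an explicit procedure. We
also obtain a proof of the root correspondence that uses neither point
counts nor algebraic geometry (Corollary~\ref{cor:kac}). The bijections
depend on choices. They need not preserve the radical of the endomorphism
algebra (Example~\ref{ex:triangle}).

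\subsection*{The duality behind Theorem B}
Let $B$ be a bimodule over an algebra $E$. Its $F$-dual $B^*$ is a
bimodule by $\langle f\phi g,b\rangle=\langle\phi,gbf\rangle$. The group
$E^\times$ acts on both by conjugation. Write $[f,b]=fb-bf$, and let
$E_b=\{f\in E:[f,b]=0\}$. A \emph{Levi subalgebra} of an algebra is a
semisimple subalgebra complementary to the radical.

\begin{theoremC}[Duality of orbits]
Suppose $F$ has dimension at most one. There is an explicit bijection
$B/E^\times\to B^*/E^\times$ such that, whenever $b$ corresponds to
$\phi$, the Levi subalgebras of $E_b$ and $E_\phi$ are conjugate in $E$.
\end{theoremC}

For a semisimple algebra the bijection is transposition. In general we
dualize one subquotient of $B$ at a time. The intermediate objects lie
partly in $B$ and partly in $B^*$, and a moment-map equation selects
those that occur.

Two ingredients have classical sources. Pairing orbits through the zero
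fibre of the moment map goes back to Pyasetskii \cite{Pya}, and
Lemma~\ref{lem:stages} is a form of Hamiltonian reduction in stages. The
reduction of a matrix problem one block at a time, with a shrinking
algebra of allowed base changes, is the method of Belitskii
\cite{Bel} and Sergeichuk \cite{Ser}. Section~\ref{sec:fundamental} uses
a special run of their algorithm.

\subsection*{Conventions and organization}
The field $F$ is always perfect. Algebras and bimodules are
finite-dimensional over $F$, and subalgebras contain the identity. By the
Wedderburn--Malcev theorem, Levi subalgebras exist and are conjugate.
Semisimple algebras are separable, so their derivations into bimodules
are inner.

Sections~\ref{sec:transpose}--\ref{sec:duality} prove Theorem~C, and
Section~\ref{sec:reflection} constructs the bijections in Theorem~B.
Section~\ref{sec:fundamental} treats the fundamental region.
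Section~\ref{sec:finite} analyses the algorithms over finite fields.
Section~\ref{sec:large} removes the dependence on the characteristic and
completes the proof of Theorem~A. Section~\ref{sec:np} concerns the
completion problem.

\section{Transposition over semisimple algebras}\label{sec:transpose}

The results of this section use two facts. A module over a semisimple
algebra is determined by its restriction to the centre. A module over a
finite product of finite extensions of $F$ is isomorphic to its $F$-dual.
If $S$ is semisimple with centre $Z$, then $S\otimes_FS^{\mathrm{op}}$ is
semisimple with centre $Z\otimes_FZ$. Hence an $S$-bimodule is determined
by its $Z$-bimodule structure.

\begin{lemma}\label{lem:transpose}
Suppose $F$ has dimension at most one. Let $S=\prod_k\Mat_{n_k}(L_k)$ be
semisimple, with transposition $s\mapsto s^\T$.
\begin{enumerate}
\item For every $S$-bimodule $N$ there is an $F$-linear bijection
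$\tau:N\to N^*$ with $\tau(sbs')=s'^\T\tau(b)s^\T$.
\item Every semisimple subalgebra $S'\subseteq S$ is conjugate to $S'^\T$.
\end{enumerate}
Consequently $\tau$ induces a bijection $N/S^\times\to N^*/S^\times$, and
the Levi subalgebras of $S_b$ and $S_{\tau(b)}$ are conjugate.
\end{lemma}
\begin{proof}
Give $N^*$ the bimodule structure $s\cdot\phi\cdot s'=s'^\T\phi s^\T$.
For $z,z'\in Z$ we have
$\langle z\cdot\phi\cdot z',b\rangle=\langle\phi,zbz'\rangle$. Thus this
is the dual of the $Z\otimes Z$-module $N$, and (i) follows.

For (ii), write $S=\End_Z(W)$ with $W=\bigoplus_kL_k^{n_k}$. Two
homomorphisms $S'\to S$ are conjugate exactly when they define isomorphic
$S'\otimes Z$-modules on $W$. The algebra $S'$ is a product of matrix
algebras over fields, so it has an anti-automorphism $\kappa$ fixing its
centre $Z'$. Compare the inclusion with $s\mapsto\kappa(s)^\T$. The two
resulting $Z'\otimes Z$-modules are dual, by the pairing
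$\op{Tr}_{Z/F}(w^\T w')$. They are therefore isomorphic. This proves (ii).

Finally, $\tau(gbg^{-1})=(g^\T)^{-1}\tau(b)g^\T$ and
$S_{\tau(b)}=(S_b)^\T$. Apply (ii) to a Levi subalgebra of $S_b$.
\end{proof}

\section{Moment maps and duality of orbits}\label{sec:duality}

Fix $E$ and $B$. A \emph{frame} is a tuple $\Phi=(P,B_0,B_1,x,\xi)$,
where $P\subseteq E$ is a subalgebra, $B_0\subseteq B_1$ are
$P$-subbimodules of $B$, and the elements $x\in B$ and $\xi\in B^*$ satisfy
\[ [P,x]\subseteq B_1,\qquad [P,\xi]\subseteq B_0^\perp. \]
Put $N=B_1/B_0$, so that $N^*=B_0^\perp/B_1^\perp$. The sets
\[ X=(x+B_1)/B_0,\qquad Y=(\xi+B_0^\perp)/B_1^\perp \]
are affine spaces over $N$ and $N^*$. The group $P^\times$ acts on them,
since $gyg^{-1}=y+[g,y]g^{-1}$. We denote points by their
representatives. Their \emph{stabilizer algebras} are
\[
 P_y=\{f\in P:[f,y]\in B_0\},\qquad
 P_\eta=\{f\in P:[f,\eta]\in B_1^\perp\}.
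\]
The stabilizers in $P^\times$ are $P_y^\times$ and $P_\eta^\times$.

The \emph{moment map} $\mu:X\times Y\to P^*$ is
\begin{equation}\label{eq:moment}
 \mu(y,\eta)(f)=\langle\eta,[f,y]\rangle=-\langle[f,\eta],y\rangle.
\end{equation}
The first expression shows that it is independent of the representative
of $\eta$, and the second does the same for $y$. Its zero set
$\mathcal Z$ is $P^\times$-stable. Let $X^\circ\subseteq X$ and
$Y^\circ\subseteq Y$ be the projections of $\mathcal Z$. We write
$X(\Phi)$, $\mathcal Z(\Phi)$, and so on when the frame varies.

\subsection{Reduction in stages}
Let $B'$ be a $P$-subbimodule with $B_0\subseteq B'\subseteq B_1$. Let
\[ \mathcal W\subseteq (x+B_1)/B'\times(\xi+B_0^\perp)/B'^\perp \]
be the image of $\mathcal Z$. For $u$ in the first factor and $v$ in the
second, put $P_u=\{f\in P:[f,u]\in B'\}$ and
$P_v=\{f\in P:[f,v]\in B'^\perp\}$. We obtain frames
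\[ \Phi_u=(P_u,B_0,B',u,\xi),\qquad \Phi^v=(P_v,B',B_1,x,v). \]
Here $X(\Phi_u)$ is the fibre of $X$ over $u$, and $Y(\Phi_u)$ is the
second factor above. Likewise $Y(\Phi^v)$ is the fibre of $Y$ over $v$,
and $X(\Phi^v)$ is the first factor.

\begin{lemma}\label{lem:stages}
We have
\begin{align*}
 X^\circ(\Phi_u)&=X^\circ\cap X(\Phi_u),&
 Y^\circ(\Phi_u)&=\{v:(u,v)\in\mathcal W\},\\
 Y^\circ(\Phi^v)&=Y^\circ\cap Y(\Phi^v),&
 X^\circ(\Phi^v)&=\{u:(u,v)\in\mathcal W\}.
\end{align*}
\end{lemma}
\begin{proof}
The moment map of $\Phi_u$ is the restriction of $\mu$ to $P_u$. Thus
the part of $\mathcal Z$ over $u$ maps to $\mathcal Z(\Phi_u)$. The first
line follows once we know that this map is onto.

Take $(y,v)\in\mathcal Z(\Phi_u)$ and lift $v$ to $\eta\in Y$. The
functional $\mu(y,\eta)$ vanishes on $P_u$, which is the kernel of
$P\to B_1/B'$, $f\mapsto[f,y]$. It therefore equals
$f\mapsto\langle\psi,[f,y]\rangle$ for some $\psi\in B'^\perp$. Then
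$(y,\eta-\psi)$ belongs to $\mathcal Z$ and maps to $(y,v)$.

For the second line, exchange $B$ and $B^*$ and use the other expression
in \eqref{eq:moment}.
\end{proof}

\subsection{Terminal frames}
Let $J=\rad P$, and choose a Levi subalgebra $S\subseteq P$. The
derivations $S\to B_1$ and $S\to B_0^\perp$ defined by $x$ and $\xi$ are
inner. Hence there are
\[
 x_0\in x+B_1,\quad \xi_0\in\xi+B_0^\perp,
 \qquad [S,x_0]=0,\quad [S,\xi_0]=0.
\]
Suppose $JN=NJ=0$. Then the maps
\[
 \delta:J\to N,\quad j\mapsto[j,y],\qquad
 \delta^*:J\to N^*,\quad j\mapsto[j,\eta]
\]
do not depend on $y\in X$ or $\eta\in Y$. Taking $y=x_0$ and $\eta=\xi_0$
shows that they are maps of $S$-bimodules. We call $\Phi$
\emph{terminal} if $JN=NJ=0$ and each of $\delta,\delta^*$ is zero or
surjective. A frame is terminal whenever $N$ is zero or simple.

\begin{lemma}\label{lem:terminal}
Let $\Phi$ be terminal, with $\mathcal Z\ne\varnothing$.
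\begin{enumerate}
\item If $\delta$ or $\delta^*$ is surjective, then $X^\circ$ and
$Y^\circ$ are single orbits. Each contains a point whose stabilizer
algebra has $S$ as a Levi subalgebra.
\item If $\delta=\delta^*=0$, then $X^\circ=X$ and $Y^\circ=Y$, and $1+J$
acts trivially on both. The maps $b\mapsto x_0+b$ and
$\phi\mapsto\xi_0+\phi$ identify them $S^\times$-equivariantly with $N$
and $N^*$. The stabilizer algebras are $S_b\oplus J$ and $S_\phi\oplus J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By symmetry, assume that $\delta$ is surjective. Conjugation by $1+j$
translates $X$ by $\delta(j)$. Hence $X$ is one orbit, $X^\circ=X$, and
$P_{x_0}=S\oplus\ker\delta$. If $\delta^*$ is surjective, the same
argument applies to $Y$.

Suppose $\delta^*=0$. By \eqref{eq:moment}, the restriction of
$\mu(y,\eta)$ to $J$ is independent of $y$. Every $\eta\in Y^\circ$
therefore satisfies $\langle\eta,[J,x_0]\rangle=0$. Since $\delta$ is
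surjective, this determines $\eta$, so $Y^\circ$ is one point. For
$s\in S$ and $j\in J$,
\[
 \langle[s,\eta],[j,x_0]\rangle
 =-\langle\eta,[s,[j,x_0]]\rangle
 =-\langle\eta,[[s,j],x_0]\rangle=0.
\]
Thus $[s,\eta]$ vanishes on $N$. We conclude that $P_\eta=P$.

(ii) The restriction of $\mu$ to $J$ is now independent of both
variables. It is zero because $\mathcal Z\ne\varnothing$. Moreover
$\mu(y,\xi_0)$ and $\mu(x_0,\eta)$ vanish on $S$. Hence $\mathcal Z$
contains $X\times\{\xi_0\}$ and $\{x_0\}\times Y$. The other assertions
follow from $\delta=\delta^*=0$ and the choice of $x_0$ and $\xi_0$.
\end{proof}

\subsection{The bijection}
We say that $y\in X$ and $\eta\in Y$ are \emph{matched} if the Levi
subalgebras of $P_y$ and $P_\eta$ are conjugate under $P^\times$.

\begin{theorem}\label{thm:frames}
Suppose $F$ has dimension at most one. For every frame there is a
bijection $X^\circ/P^\times\to Y^\circ/P^\times$ under which
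corresponding points are matched.
\end{theorem}
\begin{proof}
We induct on $\dim N$ and may assume $\mathcal Z\ne\varnothing$. If $N$
is zero or simple, apply Lemma~\ref{lem:terminal}. Case (i) is immediate.
In case (ii), send $x_0+b$ to $\xi_0+\tau(b)$, with $\tau$ as in
Lemma~\ref{lem:transpose}.

Otherwise choose $B'$ strictly between $B_0$ and $B_1$. Let $u$ and $v$
range over representatives for the $P^\times$-orbits on the two factors
containing $\mathcal W$. Lemma~\ref{lem:stages} and induction give
\begin{equation}\label{eq:chain}
\begin{aligned}
 X^\circ/P^\times
 &=\coprod_uX^\circ(\Phi_u)/P_u^\times
 \xrightarrow{\ \sim\ }\coprod_uY^\circ(\Phi_u)/P_u^\times
 =\mathcal W/P^\times\\
 &=\coprod_vX^\circ(\Phi^v)/P_v^\times
 \xrightarrow{\ \sim\ }\coprod_vY^\circ(\Phi^v)/P_v^\times
 =Y^\circ/P^\times.
\end{aligned}
\end{equation}
Suppose the orbit of $y$ goes to that of $(u,v)$ and then to that of
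$\eta$. The stabilizer algebra of $v$ in $\Phi_u$ is $P_u\cap P_v$, and
so is the stabilizer algebra of $u$ in $\Phi^v$. By induction, its Levi
subalgebras are conjugate to those of $P_y$ and to those of $P_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Theorem~\ref{thm:frames} to $(E,0,B,0,0)$. Here $\mathcal Z$
contains $B\times0$ and $0\times B^*$, so $X^\circ=B$ and $Y^\circ=B^*$.
\end{proof}

For example, let $J$ be a nilpotent algebra and take $E=F\oplus J$ and
$B=J$. We obtain a bijection between the conjugacy classes of the group
$1+J$ and its coadjoint orbits. This includes the unitriangular groups.

\section{Change of orientation and reflections}\label{sec:reflection}

Fix $\beta$, and put $M_i=F_i^{\beta_i}$ and $E=\prod_i\End_{F_i}(M_i)$.
For a summand $A'$ of $A_{ij}$, composition makes
\[ V(A')=\Hom_{F_j}(M_i\otimes_{F_i}A',M_j) \]
an $E$-bimodule. Put $V=\bigoplus_{i,j}V(A_{ij})$. The isomorphism
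classes of rank $\beta$ are the $E^\times$-orbits on $V$, and the
endomorphism algebra of $x\in V$ is $E_x$.

\begin{lemma}\label{lem:reverse}
There is an isomorphism of $E$-bimodules $V(A'^*)\cong V(A')^*$.
\end{lemma}
\begin{proof}
On both sides the $i$th factor of $E$ acts on the left and the $j$th
factor acts on the right. As modules over $F_i\otimes_FF_j$, both are
sums of $\beta_i\beta_j$ copies of $A'$. Apply the facts recalled at the
start of Section~\ref{sec:transpose}.
\end{proof}

\begin{proof}[Construction of the bijections in Theorem B]
By Lemma~\ref{lem:reverse}, the representation spaces of $\Lambda$ and
$\Lambda'$ have the form $V_1\oplus V_2$ and $V_1\oplus V_2^*$. Choose a
representative $x_1$ of each orbit on $V_1$, and apply Theorem~C to the
algebra $E_{x_1}$ and the bimodule $V_2$. This gives a bijection between
the isomorphism classes of rank $\beta$. Corresponding endomorphism
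algebras have isomorphic Levi subalgebras. It therefore restricts to a
bijection $\Ind_{\beta,L}(\Lambda)\to\Ind_{\beta,L}(\Lambda')$.

For the reflection $s_i$, first pass to the reorientation in which $i$ is
a sink. The reflection functor at $i$ is a bijection on the
indecomposables other than the vertex simple. It preserves endomorphism
algebras and changes ranks by $s_i$ \cite{BGP,DR}. Apply it, and then
return to the orientation of $\Lambda$.
\end{proof}

The assertion about running time is proved in Section~\ref{sec:finite}.

\begin{example}\label{ex:triangle}
Take the quiver with arrows $a:1\to2$, $b:2\to3$, $c:1\to3$, and the real
root $(1,2,1)$, as in \cite[Remark~2.10]{Fei}. Its indecomposable has
$a=\binom10$, $b=(0\ 1)$, $c=1$, with endomorphism algebra $F[z]/(z^2)$.

We reverse $a$. The stabilizer algebra of $(b,c)$ consists of the upper
triangular $2\times2$ matrices, and $B=F^2$ has the subbimodule
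$B'=F\binom10$. The first stage transposes the first coordinate of $a$.
In the second stage $\delta^*$ is surjective, so the remaining coordinate
of the reversed arrow may be set to zero. The new arrow is $(1\ 0)$, and
the new representation has only scalar endomorphisms.
\end{example}

\section{The fundamental region}\label{sec:fundamental}

We use Kac's inequality in the form given in \cite[Lemma~4.7]{Fei}. Let
$\gamma$ be in the fundamental region, let $0\le\zeta\le\gamma$, and put
$r_i=\zeta_i/\gamma_i$ on the support of $\gamma$. Expanding gives
\[
 (\zeta,\gamma-\zeta)=\sum_i\gamma_ir_i(1-r_i)(\gamma,\epsilon_i)
 +\sum_{\{i,j\},\,i\ne j}(\epsilon_i,\epsilon_j)\gamma_i\gamma_j(r_i-r_j)^2.
\]
Every term is nonpositive and the support is connected. Hence, for
$\zeta\ne0,\gamma$,
\begin{equation}\label{eq:inequality}
 (\zeta,\gamma-\zeta)\ge0\quad\Longrightarrow\quad
 \zeta=r\gamma\text{ for some }0<r<1,\text{ and }(\gamma,\gamma)=0.
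\end{equation}
The same computation applies to quivers with loops.

\subsection{Quivers}
\begin{proposition}\label{prop:fundamental-quiver}
Let $\gamma$ be in the fundamental region of a quiver $Q$. For each
$c\in F$ one can construct an absolutely indecomposable representation
$M_c$ of dimension $\gamma$ in polynomially many steps. These
representations are pairwise nonisomorphic.
\end{proposition}
\begin{proof}
We construct a sequence of triples $(P,B_1,x)$, starting from $(E,V,0)$.
In each triple $P\subseteq E$ is a subalgebra, $B_1\subseteq V$ is a
$P$-subbimodule, and $[P,x]\subseteq B_1$. We also keep $J=\rad P$ and a
Levi subalgebra $S=\prod_k\Mat_{n_k}(F)$ with explicit matrix units.

Suppose $B_1\ne0$. Using the matrix units, choose a simple quotient
$N=B_1/B_0$ of $B_1/(JB_1+B_1J)$. It is the space of $n_k\times n_l$
matrices for some $k,l$. With $x_0$ and $\delta$ as in
Section~\ref{sec:duality}, define $x'$ modulo $B_0$ as follows.
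\begin{enumerate}
\item If $\delta\ne0$, take $x'=x_0$.
\item If $\delta=0$ and $k\ne l$, add to $x_0$ the matrix
$\binom{1}{0}$ or $(1\ 0)$ of maximal rank, where $1$ is an identity block.
\item If $\delta=0$ and $k=l$, add to $x_0$ a single Jordan block with
eigenvalue $c$.
\end{enumerate}
The next triple is $(P',B_0,x')$, where $P'=\{f\in P:[f,x']\in B_0\}$. In
(i), $S$ is a Levi subalgebra of $P'$. In (ii), the factors $k$ and $l$
are replaced by matrix algebras of sizes $\min(n_k,n_l)$ and $|n_k-n_l|$.
In (iii), the factor $k$ is replaced by $F$. Thus the new data are
obtained by linear algebra.

After at most $\dim V$ stages we reach $B_1=0$. Let $M_c$ be the final
$x$. It is congruent to each earlier $x$ modulo the corresponding $B_1$.
By induction, its endomorphisms lie in every $P$. The final $P$ is
therefore $\End(M_c)$, and its semisimple quotient is split. It remains
to show that it has no nontrivial idempotent.

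Let $e\in\End(M_c)$ be an idempotent, put $e'=1-e$, and let $\zeta$ be
the dimension vector of $eM_c$. For a bimodule $U$, write
$o(U)=\dim eUe'+\dim e'Ue$. At each stage there is an exact sequence of
$P'$-bimodules
\begin{equation}\label{eq:four-term}
 0\longrightarrow P'\longrightarrow P
 \xrightarrow{\,f\mapsto[f,x']\,}N\longrightarrow T\longrightarrow0.
\end{equation}
In cases (i) and (ii), $T=0$. In case (iii), the image of $e$ in
$\Mat_{n_k}(F)$ commutes with a Jordan block, so it is $0$ or $1$. Then
$o(N)=0$. In all cases $o(T)=0$, so $o(P)-o(B_1)$ is the same for every
triple. Comparing the first and last gives
\[ (\zeta,\gamma-\zeta)=o(E)-o(V)=o(\End(M_c))\ge0. \]
If $e$ is nontrivial, \eqref{eq:inequality} gives $\zeta=r\gamma$ with
$0<r<1$.

Cases (i) and (ii) preserve $\dim P-\dim B_1$, by \eqref{eq:four-term}.
This number starts at $(\gamma,\gamma)/2\le0$ and is positive at the end.
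Hence case (iii) occurs. Consider its first occurrence. Let $\gamma_l$ be
the dimension vector of the image of a primitive idempotent in the $l$th
factor of $S$ at that stage. These vectors are linearly independent.
Indeed, they start as simple roots, case (i) leaves them unchanged, and
case (ii) replaces two of them by their sum and at most one of the two.

We have $\gamma=\sum_ln_l\gamma_l$ and $\zeta=\sum_lm_l\gamma_l$, where
$m_l$ is the rank of $e$ in the $l$th factor. Thus $m_l=rn_l$ for all
$l$. This contradicts $m_k\in\{0,n_k\}$, and $M_c$ is absolutely
indecomposable.

The stages before the first occurrence of (iii) do not depend on $c$. An
isomorphism $M_c\to M_{c'}$ lies in the algebra $P$ of that stage and
conjugates the two Jordan blocks. Therefore $c=c'$.
\end{proof}

\subsection{Species}
\begin{proposition}\label{prop:fundamental-species}
Let $\gamma$ be in the fundamental region of an acyclic species. An
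indecomposable of rank $\gamma$ can be obtained from a semisimple
representation by decomposing representations and forming nonsplit
extensions, at most $\dim E+|\gamma|$ times.
\end{proposition}
\begin{proof}
Start with the semisimple representation of rank $\gamma$. Decompose the
current representation into indecomposables. If two of the summands have
a nonsplit extension, replace their sum by its middle term. This strictly
lowers the dimension of the endomorphism algebra, so it can be repeated
at most $\dim E$ times.

At the end, complementary summands have no extensions in either
direction. The Euler form then gives $(\zeta,\gamma-\zeta)\ge0$ for the
rank $\zeta$ of every summand. By \eqref{eq:inequality}, the result is
indecomposable unless $(\gamma,\gamma)=0$ and $\gamma$ is nonprimitive.

In the remaining case the support is affine, and $\gamma=m\gamma_0$ for
its primitive null root $\gamma_0$. The first part constructs an
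indecomposable $U$ of rank $\gamma_0$. It is regular, and the regular
representations form a product of tubes \cite{DR,Rin76}. Since $U$ has a
self-extension, its regular length is at least the period $h$ of its
tube. The ranks of the $h$ simple regular objects add up to a multiple of
$\gamma_0$, so the length is exactly $h$. Let $U_k$ be the object of
length $kh$ with the same regular socle. Then $\End(U)$ is a division
algebra, and $\Ext^1(U,U_k)$ has dimension one over it. Every nonsplit
extension of $U$ by $U_k$ therefore has middle term $U_{k+1}$. After
$m-1$ such extensions we reach $U_m$.
\end{proof}

\begin{corollary}\label{cor:kac}
Over a field of dimension at most one, the ranks of the indecomposable
representations of a species are its positive roots. A real root has
exactly one class. For a quiver, an imaginary root has at least $|F|$
absolutely indecomposable classes.
\end{corollary}
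\begin{proof}
Let $\beta\in\mathbb N^I$ be nonzero and not a simple root. If
$(\beta,\epsilon_i)>0$ for some $i$, replace $\beta$ by $s_i\beta$. This
lowers the height and preserves the set of roots. By Theorem~B, it also
preserves the set of indecomposables up to bijection. We end at a simple
root, at a vector in the fundamental region, or at a vector with a
negative coordinate or disconnected support. In the last case there is
neither a root nor an indecomposable. In the fundamental region, choose
an acyclic reorientation and apply
Propositions~\ref{prop:fundamental-quiver}
and~\ref{prop:fundamental-species}.
\end{proof}

For the three classes of fields listed in the Introduction, the root
correspondence is due to \cite{Kac80,Kac82,DX,Hubery,Fei}. What is new
in those cases is the construction.

\section{Algorithms over finite fields}\label{sec:finite}

In this section $F$ is finite of characteristic $p$. Algebras and
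bimodules are given by structure constants. We encode subspaces by
reduced echelon bases and cosets by reduced representatives. A procedure
is \emph{efficient} if it is deterministic and its running time is
polynomial in the input size and $p$.

The following can be computed efficiently: the radical of an algebra, an
isomorphism of a semisimple algebra with a product of matrix algebras, a
simple submodule, and a decomposition into indecomposable modules
\cite{Ronyai}; a Levi subalgebra \cite{GIKR}; and an isomorphism between
two isomorphic modules \cite{BL}.

\subsection{Transporting one point}
\begin{proposition}\label{prop:transport}
Given a frame and $y\in X^\circ$, one can efficiently find a point
$\eta\in Y^\circ$ matched with $y$.
\end{proposition}
\begin{proof}
Suppose first that $N$ is zero or simple. Compute $J$ and $S$, and find
$x_0$ and $\xi_0$ by solving linear equations. In case (i) of
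Lemma~\ref{lem:terminal}, return any solution of the linear equations
$\mu(y,\eta)=0$. In case (ii) with $N\ne0$, find a nonzero solution
$\tau$ of the linear equations in Lemma~\ref{lem:transpose}(i). It is
bijective because $N$ is simple. Return $\xi_0+\tau(y-x_0)$.

Otherwise find $B'$ strictly between $B_0$ and $B_1$, and let $u$ be the
image of $y$. By Lemma~\ref{lem:stages}, $y\in X^\circ(\Phi_u)$. A
recursive call gives $v\in Y^\circ(\Phi_u)$. The same lemma shows that
$u\in X^\circ(\Phi^v)$, and a second call gives
$\eta\in Y^\circ(\Phi^v)\subseteq Y^\circ$. As in
Theorem~\ref{thm:frames}, $\eta$ is matched with $y$.

The two calls concern $B'/B_0$ and $B_1/B'$. Their dimensions are
positive and add up to $\dim N$, so there are at most $2\dim N$ recursive
calls altogether. Each works inside the original spaces $E$, $B$, and
$B^*$.
\end{proof}

Taking $(E_{x_1},0,V_2,0,0)$ as in Section~\ref{sec:reflection}, we can
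efficiently reorient an indecomposable while preserving its rank and
residue endomorphism field.

\subsection{Transporting isomorphism classes}
To compute the bijection \eqref{eq:chain} itself, we must select orbit
representatives consistently. A \emph{canonical form} assigns to each
point a point of its orbit that depends only on the orbit. Qiao--Sun
\cite{QS} give a Las Vegas polynomial-time algorithm for a canonical form
of tuples of square matrices over a finite field under simultaneous
conjugation.

\begin{lemma}\label{lem:canonical}
Fix $F$. For any frame, a canonical form for $P^\times$ acting on $X$,
together with a conjugating element, can be computed in Las Vegas
polynomial time. The same holds for $Y$.
\end{lemma}
\begin{proof}
If $N$ has a nonzero proper subbimodule $B'/B_0$, first put the image $u$
of $y$ into canonical form. Then treat the fibre over $u$ under
$P_u^\times$. This reduces the problem to at most $\dim N$ cases in which
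$N$ is simple. If $\delta\ne0$, the canonical form is $x_0$, and a
conjugating element $1+j$ is found by linear algebra. If $\delta=0$, we
must treat $S^\times$ acting on $N$.

Write $S=\End_Z(W)$ as in Lemma~\ref{lem:transpose}. Every simple
$S$-bimodule embeds in $\End_F(W)=W\otimes_FW^*$. Fix such an embedding
of $N$, and let $\mathbf z$ be a basis of $Z$. Then $b,b'\in N$ are
$S^\times$-conjugate exactly when the tuples $(\mathbf z,b)$ and
$(\mathbf z,b')$ are conjugate under $\op{GL}_F(W)$.

Compute the Qiao--Sun form $(\mathbf z_1,b_1)$ of $(\mathbf z,b)$. The
deterministic isomorphism algorithm gives $g$, depending only on
$\mathbf z_1$, with $g\mathbf z_1g^{-1}=\mathbf z$. Then $gb_1g^{-1}$
lies in the $S^\times$-orbit of $b$ and depends only on that orbit.
Another isomorphism computation gives the conjugating element. The
argument for $Y$ is symmetric.
\end{proof}

\begin{proof}[End of the proof of Theorem B]
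Use the canonical forms of Lemma~\ref{lem:canonical} as the
representatives $x_1$ in Section~\ref{sec:reflection} and $u,v$ in
\eqref{eq:chain}. Make every other choice by a deterministic procedure
applied to the encoded frame.

Now run the algorithm of Proposition~\ref{prop:transport} with two
changes. Before the first recursive call, conjugate $y$ so that $u$ is in
canonical form. Before the second, conjugate $(u,v)$ so that $v$ is in
canonical form. The algorithm then computes exactly \eqref{eq:chain}, and
the number of calls is unchanged. For the inverse, perform the two calls
in the opposite order and use $\tau^{-1}$. Reflection functors at sinks
and sources require only linear algebra.
\end{proof}

\section{Large characteristic and characteristic zero}\label{sec:large}

The algorithms of Section~\ref{sec:finite} factor polynomials over $F$,
which accounts for their dependence on $p$. Over $\mathbb Q$ there is a
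further difficulty: the stabilizer algebras can involve noncommutative
division algebras, and Lemma~\ref{lem:transpose} does not apply. We avoid
both problems for absolutely indecomposable points.

Put $n=\dim E+\dim B$, and assume that $\op{char}F$ is zero or greater
than $n$. The radical of a subalgebra of $E$ is then the kernel of its
trace form. A Levi subalgebra is found by solving polynomially many
linear systems \cite{GIKR}. Call a point \emph{absolute} if its
stabilizer algebra has Levi subalgebra $F$.

\begin{lemma}\label{lem:large}
Let $S$ be semisimple and let $N\ne0$ be an $S$-bimodule with
$\dim S+\dim N\le n$. Given an absolute point $b\in N$, one can find in
polynomially many steps either a nonzero proper subbimodule of $N$ or an
absolute point $\phi\in N^*$.
\end{lemma}
\begin{proof}
Over $\Fbar$, write $S=\prod_v\Mat_{n_v}(\Fbar)$. Then $N$ is the
representation space of a quiver $\Gamma$, possibly with loops, in
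dimension $\mathbf n=(n_v)$. The space $N^*$ belongs to
$\Gamma^{\mathrm{op}}$. Absolute points are those that become
indecomposable over $\Fbar$, so $\Gamma$ is connected. We use $\Gamma$
only to justify the algorithm, which works over $F$.

\smallskip\noindent\emph{Reduction to constant valencies.}
Consider the traces of a central element $z=(z_v)$ acting on $S$, on $N$
from the left, and on $N$ from the right. They are
\[
 \sum_vz_vn_v^2,\qquad
 \sum_vz_vn_v\sum_{w\to v}n_w,\qquad
 \sum_vz_vn_v\sum_{v\to w}n_w.
\]
The trace form of the centre is nondegenerate. We can therefore compute
the three central elements whose coordinates are the coefficients of
$z_v$ in these sums. The coordinates are integers between $0$ and $n$.
Trying these integers gives the idempotents $e_1,\dots,e_r\in S$ of the
simultaneous eigenspaces.

If two of the subbimodules $e_kNe_l$ are nonzero, we return one of them.
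Otherwise all arrows go from one class of vertices to one class, so
$r\le2$. The dimensions $n_v$ and the numbers of incoming and outgoing
arrows are constant on each class. We claim that one of the following
holds:
\begin{enumerate}
\item a general point of $N^*$ over $\Fbar$ is indecomposable;
\item $\Gamma$ is an oriented cycle and $\mathbf n$ is constant;
\item every vertex is a sink or a source, and $(\mathbf n,\epsilon_v)=0$
for all $v$.
\end{enumerate}
If $r=1$, each vertex has the same number $a$ of incoming and outgoing
arrows. For $a=1$ we have (ii). For $a\ge2$, the vector $\mathbf n$ is in
the fundamental region and has negative square. It is then a Schur root
\cite{Kac80,Kac82}, which gives (i).

If $r=2$, one class consists of sinks and the other of sources. Whenever
the vertices of one class pair positively with the dimension vector,
apply the reflection functors at all of them. The new vector is smaller
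and is still constant on the classes. Starting from $b$, we reach either
a vertex simple or a sincere vector in the fundamental region. In the
second case, if the square is zero, the vector is fixed by all
reflections. It then equals $\mathbf n$, and (iii) holds. In the
remaining cases we have reached a Schur root. Reflection functors
preserve endomorphism algebras, so $\mathbf n$ is a Schur root of
$\Gamma$. By duality it is one of $\Gamma^{\mathrm{op}}$, and (i) holds.

The three computed central elements tell us whether (ii) or (iii) holds.
We now treat the cases separately.

\smallskip\noindent\emph{Case \textup{(i)}.}
Start with $\phi=0$. For $\psi$ in a fixed basis of $N^*$ and
$t\in\{1,\dots,n\}$, replace $\phi$ by $\phi+t\psi$ whenever this lowers
$\dim S_\phi$. There are at most $n$ replacements.

At the end, let $\rho$ be the rank of $f\mapsto[f,\phi]$. The minors of
size $\rho+1$ of $f\mapsto[f,\phi+t\psi]$ have degree at most $n$ in $t$
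and vanish at $t=0,\dots,n$. They are therefore zero. Their first-order
terms give $[S_\phi,\psi]\subseteq[S,\phi]$. Thus every endomorphism of
$\phi$ commutes with
\[ \Ext^1(\phi,\phi)=N^*/[S,\phi], \]
and this remains true over $\Fbar$.

Applied to an idempotent, this says that complementary summands of $\phi$
have no extensions in either direction. If such summands were both
nonzero, the direct-sum morphism for their dimension vectors would have
surjective differential at $\phi$. A general point would then be
decomposable. Hence $\phi$ is absolute.

\smallskip\noindent\emph{Case \textup{(ii)}.}
If the cycle has length one, $N$ and $N^*$ are isomorphic simple
bimodules. Find a nonzero bimodule map between them and return the image
of $b$. Suppose the length is greater than one, and compute
$\mathfrak a=\{s\in S:sb=0\}$.

If $\mathfrak a=0$, all arrows of $b$ are invertible. The equations
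$\langle\phi,sb\rangle=\tr(s\mid S)$ have a unique solution. It is a
nonzero scalar multiple of the tuple of inverse arrows, so $S_\phi=S_b$.

If $\mathfrak a\ne0$, Fitting's lemma shows that $b$ is nilpotent over
$\Fbar$. It is then uniserial, so exactly one arrow fails to be
surjective. Thus $\mathfrak a$ is supported at one vertex, and
$S\mathfrak aN$ is a nonzero proper subbimodule.

\smallskip\noindent\emph{Case \textup{(iii)}.}
Let $S_1$ be the factor of $S$ at the sinks. At a sink $v$, the incoming
map $b_v$ is surjective and its source has dimension $2n_v$. The right
$S_1$-module $K=\{\phi\in N^*:\langle\phi,S_1b\rangle=0\}$ becomes
\[ \bigoplus_{v\text{ a sink}}\Hom(\Fbar^{\,n_v},\ker b_v) \]
over $\Fbar$. Suppose $\phi S_1=K$. Then every component of $\phi$ is an
isomorphism onto $\ker b_v$. So $\phi$ is the reflection of $b$ at all
sinks, and it is absolute.

To find such a $\phi$, repeat the search of case (i) with a basis of $K$,
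now increasing $\dim\phi S_1$. If some component $\phi_v$ is singular,
some basis vector $\psi$ induces a nonzero map
$\ker\phi_v\to\op{coker}\phi_v$. The rank of $s\mapsto(\phi+t\psi)s$ is
then larger for general $t$, and hence for some $t\in\{1,\dots,n\}$. The
search therefore ends at a generator.
\end{proof}

\begin{proposition}\label{prop:large}
Given a frame and an absolute point $y\in X^\circ$, one can find an
absolute point $\eta\in Y^\circ$ in a number of steps polynomial in $n$.
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:stages} and~\ref{lem:terminal} hold over every perfect
field. If the frame is not terminal, we find a nonzero proper subbimodule
of $N$ by linear algebra. It is $JN+NJ$ if this is nonzero. Otherwise it
is the image of $\delta$ or the annihilator of the image of $\delta^*$.

If the frame is terminal and case (i) of Lemma~\ref{lem:terminal} holds,
return any solution of $\mu(y,\eta)=0$. In case (ii) with $N\ne0$, apply
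Lemma~\ref{lem:large} to $b=y-x_0$. If it returns $\phi$, we return
$\xi_0+\phi$. Otherwise it gives a nonzero proper subbimodule, which is
stable under $P$ because $J$ annihilates $N$.

Whenever a subbimodule has been found, make the two recursive calls of
Proposition~\ref{prop:transport}. The first returns an absolute point $v$
of $\Phi_u$. Its stabilizer algebra $P_u\cap P_v$ is also that of $u$ in
$\Phi^v$, so the input to the second call is absolute. As before, there
are at most $2\dim N$ recursive calls.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply height-lowering reflections to write
\[ \alpha=s_{i_1}\cdots s_{i_l}\gamma,\qquad l\le|\alpha|, \]
where $\gamma$ is a simple root or lies in the fundamental region. All
intermediate vectors are positive roots bounded by $\alpha$. Start with
the vertex simple or with the representation $M_0$ of
Proposition~\ref{prop:fundamental-quiver}. For $k=l,\dots,1$, reorient so
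that $i_k$ is a sink and apply its reflection functor. Finally return to
the orientation of $Q$.

There are at most $|\alpha|+1$ reorientations. Each concerns an algebra
and a bimodule whose dimensions add up to at most
$n_0=|\alpha|^2(1+|Q_1|)$. If $\op{char}F$ is zero or greater than $n_0$,
use Proposition~\ref{prop:large}. Otherwise $F=\mathbb F_p$ with
$p\le n_0$, and the running time in Proposition~\ref{prop:transport} is
polynomial in $n_0$. In both cases absolute indecomposability is
preserved. This proves the first assertion.

For a species over a finite field, start instead with
Proposition~\ref{prop:fundamental-species} in an acyclic reorientation.
Its decompositions and extensions can be computed efficiently. Then use
Proposition~\ref{prop:transport} for every reorientation.
\end{proof}

\section{The completion problem}\label{sec:np}

A \emph{partial representation} prescribes some entries of the arrow
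matrices and leaves the others free. Kac \cite{Kac19} related the
construction problem to deciding whether a partial representation has an
absolutely indecomposable completion. Theorem~A shows that the former
problem is easy. The latter is as hard as possible.

\begin{proposition}\label{prop:np}
Fix a finite field $F$. It is NP-complete to decide whether a partial
representation has an absolutely indecomposable completion. This remains
true for acyclic quivers with three vertices and dimension vectors in the
fundamental region.
\end{proposition}
\begin{proof}
The problem is in NP by the test in \cite{Kac19}. Peeters \cite{Peeters}
proved that it is NP-hard to decide whether a square matrix over $F$,
with some entries prescribed, has a completion of rank at most three.
Let $U$ be such a partial matrix, of size $m$.

Take $3m+3$ arrows $1\to2$, $m$ arrows $2\to3$, and one arrow $1\to3$.
The vector $(1,2m,1)$ lies in the fundamental region. Give the arrow
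$1\to3$ the value $1$, and make $2m$ of the arrows $1\to2$ zero. Assemble
the remaining arrows into
\[
 a=\begin{pmatrix}I_m&0\\0&W\end{pmatrix}:F^{m+3}\to F^{2m},
 \qquad
 b=\begin{pmatrix}U&-I_m\end{pmatrix}:F^{2m}\to F^m,
\]
where $W$ is an $m\times3$ matrix with all entries free.

In any decomposition, over any extension field, the spaces at vertices
$1$ and $3$ lie in the same summand. A completion is therefore absolutely
indecomposable exactly when the simple at vertex $2$ is not a summand.
This means $\ker b\subseteq\im a$. Since $\ker b$ is the graph of $U$,
the condition is $\im U\subseteq\im W$. A suitable $W$ exists precisely
when the completed matrix $U$ has rank at most three.
\end{proof}

\end{document}
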